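\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ri}{\mathfrak{o}}
\newcommand{\mi}{\mathfrak{p}}
\newcommand{\p}{\varpi}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
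\numberwithin{equation}{section}

\title[Newforms and the moduli of K3 surfaces]{Newforms in Arthur packets and the cohomology of the moduli spaces of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cF_g$ be the moduli space of quasi-polarized K3 surfaces of genus $g$. It is a Shimura variety for $\SO(19,2)$ of paramodular level $g-1$. We count newforms and oldforms in Arthur packets of $p$-adic $\SO(2n+1)$, and use this to determine the $L^2$-cohomology of $\cF_g$ for every $g$. We deduce that every algebraic cycle on $\cF_g$, in any codimension, is homologous to a combination of Noether--Lefschetz classes. The odd cohomology of $\cF_g$ vanishes below degree $17$, and this bound is sharp.
\end{abstract}

\maketitle

\section*{Introduction}
Newform theory turns the classification of automorphic representations into information about one fixed level. The model for such results is the following theorem on modular curves.

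\begin{thm}[\cite{AL}, \cite{Cas}]\label{thm:AL}
The space $H^1(X_0(N),\C)$ is the direct sum, over the normalized newforms $f$ of weight two and level $N_f\mid N$, of $\prod_p(v_p(N/N_f)+1)$ copies of a plane of Hodge type $(1,0)+(0,1)$.
\end{thm}

The multiplicity is a product of dimensions of spaces of local oldforms. The local theory was extended to $\GL(n)$ by Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS1} and Reeder \cite{Ree}, to $\mathrm{PGSp}(4)$ by Roberts and Schmidt \cite{RS}, and to unramified odd unitary groups by Miyauchi \cite{Miy} and Atobe, Oi and Yasuda \cite{AOY}. For $\SO(2n+1)$ it was conjectured by Gross \cite{Gro}. Tsai \cite{Tsa} studied the supercuspidal case, and Cheng proved uniqueness of newforms \cite{Ch1} and reduced their existence to that case \cite{Ch2}.

Most of this work concerns generic representations. In higher rank, however, the cohomology outside the middle degree comes from non-generic ones. For $\mathrm{U}(2,1)$, Miyauchi \cite[Section 3]{Miy} found that the non-generic constituent of a principal series has fixed vectors only if the inducing character of the general linear factor is unramified, and he counted these vectors. Related results are known for $\mathrm{PGSp}(4)$ (\cite{RS}, \cite{Sch}) and $\GL(n)$ (\cite{AKY}). We prove a statement of this kind for Arthur packets of $\SO(2n+1)$. Our aim is to obtain from it the analogue of Theorem~\ref{thm:AL} for the moduli of K3 surfaces.

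Let $\cF_g$ be the coarse moduli space of complex K3 surfaces with a primitive quasi-polarization of degree $2g-2$. It has dimension $19$. A \emph{Noether--Lefschetz cycle} of codimension $i$ is a component of the locus where the Picard rank is at least $i+1$. Let $\lambda$ be the Hodge class, and let $\NL^j\subset H^{2j}(\cF_g,\Q)$ be the span of the classes $\lambda^{j-i}[Z]$, where $Z$ is such a cycle of codimension $i\leq j$. These spaces make up the image in cohomology of the tautological ring of Marian, Oprea and Pandharipande (\cite{MOP}, \cite{PY}, \cite{BL}).

Bergeron, Li, Millson and M{\oe}glin \cite{BLMM} proved that $H^{2j}(\cF_g,\Q)=\NL^j$ for $j\leq4$, and that the Hodge classes lie in $\NL^j$ for $j\leq6$. Their method applies at any level, and it does not reach the middle third of the degrees. For $g=2$ the Chow ring was computed by Canning, Oprea and Pandharipande \cite{COP}.

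Firstly, we count the paramodular vectors in tempered representations (Theorem~\ref{thm:temp}). We need the formula conjectured by Gross and Tsai, so we include a proof of it.

Secondly, we pass to Arthur packets by a twisted trace computation on $\GL(2n)$ (Theorem~\ref{thm:packet}). If a packet has a paramodular vector, then the non-tempered part of its parameter is unramified. For the packets needed later we also find the number of oldforms and the Atkin--Lehner signs.

Thirdly, we apply Arthur's multiplicity formula. Whatever $g$ is, the non-tempered constituents of a contributing parameter now have level one, so they appear in the short list of Chenevier and Lannes \cite{CL}. This gives a formula for the $L^2$-cohomology of $\cF_g$ in all degrees (Theorem~\ref{thm:coh}), and in particular for the Betti numbers of $\cF_g$ up to degree $17$. The computation follows the level one method of \cite{CL}, which Horinaga and Ma \cite{HM} have used to construct holomorphic forms on orthogonal modular varieties of discriminant $-2$.

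Finally, we show that all classes of even degree are theta lifts, following the strategy of \cite{BMM} and \cite{BLMM}. In the middle third, vanishing central $L$-values can obstruct this. Here the only one that could do so belongs to the cusp form of weight $18$, and the parameters concerned turn out to contribute in odd degree.

Recall that the pure part $W_jH^j(\cF_g)$ is all of $H^j(\cF_g)$ for $j\leq17$, and that algebraic classes always lie in the pure part.

\begin{thm}\label{thm:main}
Let $g\geq2$.

(1) For every $j$ we have $W_{2j}H^{2j}(\cF_g,\Q)=\NL^j$. In particular, the class of every algebraic cycle on $\cF_g$ is tautological, and $H^{2j}(\cF_g,\Q)=\NL^j$ for $j\leq8$.

(2) If $j$ is odd and $j\neq17,19,21$, then $W_jH^j(\cF_g,\Q)=0$. In particular, $H^j(\cF_g,\Q)=0$ for odd $j\leq15$.

(3) The space $H^{17}(\cF_g,\Q)$ has Hodge type $(17,0)+(0,17)$. It is not zero if $g\equiv1\pmod{70}$.

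(4) A smooth projective model of $\cF_g$ has no non-zero holomorphic $j$-form unless $j=0$, $17$ or $19$.
\end{thm}

Like \cite{BLMM}, we rely on Arthur's classification \cite{Art}. See \cite{AGIKMS} for the status of the references on which it depends.

\section{Preliminaries}
In subsection~\ref{ss:not} we describe the paramodular groups by means of lattices in a space of one more dimension. In subsection~\ref{ss:art} we list the facts on local Arthur packets that we use.

\subsection{Notation}\label{ss:not}
Let $F$ be a finite extension of $\Q_p$, where $p=2$ is allowed. The symbols $\ri$, $\mi$, $\p$, $q$ have their usual meaning, $\nu$ is the absolute value, and $\ee$ is an additive character with conductor $\ri$. We write $S_k$ for the irreducible representation of $\mathrm{SL}_2(\C)$ of dimension $k$. For a representation $\phi$ of $W_F\times\mathrm{SL}_2(\C)$ we put $\ep(s,\phi,\ee)=\ep(\phi)q^{-a(\phi)(s-1/2)}$.

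Let $n\geq1$. Let $V'$ have basis $e_i,f_i$ $(1\leq i\leq n+1)$ and quadratic form $Q(\sum a_ie_i+b_if_i)=\sum a_ib_i$. Put
\[
x=e_{n+1}-f_{n+1},\qquad V=x^\perp,\qquad G=\SO(V).
\]
The flag $E_i=\langle e_1,\dots,e_i\rangle$ defines Borel subgroups $B=TU$ of $G$ and $B'=T'U'$ of $\SO(V')$, and $U=U'\cap G$.

Let $\cX$ be the set of homothety classes of lattices $L\subset V'$ on which $c^{-1}Q$ is integral and unimodular for some $c\in F^\times$. For $\mu$ in $\Z^{n+1}$ or $(\frac12+\Z)^{n+1}$, put $\delta=0$ or $\frac12$ respectively, and
\[
L_\mu=\bigoplus_i\ \mi^{\delta+\mu_i}e_i\oplus\mi^{\delta-\mu_i}f_i .
\]
The Iwasawa decomposition says that $\cX$ is the disjoint union of the orbits $U'L_\mu$.

If $x_L$ generates $L\cap Fx$, we call the valuation of $c^{-1}Q(x_L)$ the \emph{level} of $L$. Thus $L_\mu$ has level $2|\mu_{n+1}|$. By Eichler's criterion, the classes of level $m$ form a single $G$-orbit. Let $L^m$ be $L_\mu$ for $\mu=(-m/2,\dots,-m/2)$. Its stabilizer $K_m$ in $G$ is the paramodular group of \cite{Gro}. The lattice $L^m\cap V$ is similar to the sum of $n$ hyperbolic planes and a line with form $\p^my^2$, and $K_m$ consists of its proper isometries that act trivially on the discriminant group.

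Let $w_m$ be a proper isometry of $L^m\cap V$ acting by $-1$ on the discriminant group. If $\iota$ is the reflection of $V'$ in $x$, then $\iota L^m=w_mL^m$.

\begin{defn}
For a representation $\pi$ of $G$ of finite length, put
\[
D(\pi)=\sum_{m\geq0}\dim\pi^{K_m}\,X^m,\qquad
D^w(\pi)=\sum_{m\geq0}\operatorname{tr}(w_m\,|\,\pi^{K_m})\,X^m .
\]
\end{defn}

Both series are additive in $\pi$.

\begin{rem}\label{rem:deform}
The restriction of a parabolically induced representation to a compact subgroup does not change when the inducing data are twisted by a positive character. So $D$ and $D^w$ do not change either.
\end{rem}

\subsection{Arthur packets}\label{ss:art}
For a symplectic $L$-parameter $\phi$ of dimension $2n$ and a character $\chi$ of its component group that is trivial on the centre, let $I(\phi,\chi)$ be the standard module of $G$. If $\phi$ is tempered, this module is irreducible, and it is generic exactly when $\chi=1$. Let $I_\phi$ be the standard module of $\GL_{2n}(F)$.

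An Arthur parameter is a symplectic representation $\psi=\bigoplus\phi_j\boxtimes S_{d_j}$ of dimension $2n$, with each $\phi_j$ irreducible and bounded on $W_F$. It determines an $L$-parameter $\phi_\psi$, the Langlands quotient $\pi_\psi$ of $I_{\phi_\psi}$, and a packet $\Pi_\psi$ for $G$. The packet is multiplicity free \cite{Moe2}, and each member $\pi$ carries a character $\langle\cdot,\pi\rangle$ of the component group of $\psi$. Let $s_\psi$ be the image of $-1$ in the second $\mathrm{SL}_2(\C)$.

We use two facts from \cite[Section 2.2]{Art}. First, there are integers $n(\psi,\phi)$, with $n(\psi,\phi_\psi)=1$, giving an identity of twisted characters
\begin{equation}\label{eq:tw}
\widetilde\pi_\psi=\sum_\phi n(\psi,\phi)\,\widetilde I_\phi .
\end{equation}
Here $\phi$ runs over the symplectic parameters with the same cuspidal support as $\pi_\psi$. The outer automorphism acts on $I_\phi$ with the Whittaker normalization, and on $\pi_\psi$ by passage to the quotient.

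Second, let $s$ be an element with $s^2=1$ in the centralizer of $\psi$, with eigenspaces $\psi_\pm$. Then
\begin{equation}\label{eq:endo}
\sum_{\pi\in\Pi_\psi}\langle s_\psi s,\pi\rangle\,\pi
=\sum_{\phi_+,\phi_-}n(\psi_+,\phi_+)\,n(\psi_-,\phi_-)\sum_\chi\chi(s)\,I(\phi_+\oplus\phi_-,\chi).
\end{equation}
On the right, $s$ denotes the element that acts by $\pm1$ on $\phi_\pm$. Every element of the component group of $\psi$ is represented by such an $s$.

\section{Conductors of tempered representations}
In this section $\pi$ is an irreducible tempered representation of $G$ with parameter $\phi$, and $a=a(\phi)$. We show that its paramodular vectors of all levels form a free module of rank one over a Hecke algebra.

The character $\ee(u_{12}+\dots+u_{n,n+1})$ of $U'$, read off from the action on $E_{n+1}$, restricts to a generic character of $U$. We denote both by $\ee$, and write $W_v$ for the Whittaker function of $v$ when $\pi$ is generic. The argument for the next lemma is due to Gan and Savin \cite{GS}; see also \cite{AOY} and \cite[Lemma 6.5]{Ch1}.

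\begin{lem}\label{lem:gen}
If $v\in\pi^{K_m}$ is not zero, then $\pi$ is generic and $W_v|_T\neq0$.
\end{lem}
\begin{proof}
Let $H\simeq\SO_{2n}(F)$ be the subgroup fixing $e_{n+1}$ and $f_{n+1}$. Then $H\cap K_m$ is hyperspecial. The function $\langle\pi(h)v,v\rangle$ on $H$ is square integrable, and it is integrable against the tempered spherical functions \cite{II}. Its spherical transform is continuous and not zero. So there are an irreducible tempered unramified principal series $\sigma$ of $H$ and an invariant form on $\pi\otimes\sigma$ that does not vanish on $v\otimes\sigma^{H\cap K_m}$.

The parameter of $\sigma$ has the form $\rho\oplus\rho^\vee$, so the Gross--Prasad character is trivial. Hence $\pi$ is generic by \cite{Wal}. The Rankin--Selberg integral for $\SO_{2n+1}\times\GL_n$ (\cite{Sou1}) is a non-zero invariant form on $\pi\otimes\sigma$. By multiplicity one (\cite{AGRS}, \cite{Wal}) it is proportional to the first form. By the Iwasawa decomposition of $H$, its value on $v$ and the spherical vector is a linear combination of the $W_v(t)$, $t\in T$.
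\end{proof}

Assume from now on that $\pi$ is generic. The adjoint group $\widetilde G$ of $\SO(V')$ acts transitively on $\cX$ with hyperspecial stabilizers. Its spherical Hecke algebra $\cH=\mathrm{End}_{\widetilde G}\,C_c(\cX)$ is the ring of Weyl invariant functions on the maximal torus
\[
\widehat T=\{(z_1,\dots,z_{n+1},\zeta)\ |\ \zeta^2=z_1\cdots z_{n+1}\}
\]
of $\mathrm{Spin}_{2n+2}(\C)$. We write $z$ for a point of $\widehat T$. The ring $\cH$ is a polynomial ring in the fundamental characters. We filter it by giving degree $2\mu_1$ to the irreducible character with highest weight $\mu$. The two half-spin characters have degree one, and the other $n-1$ fundamental characters have degree two. Put
\[
M=(C_c(\cX)\otimes\pi)_G=\bigoplus_{m\geq0}\pi^{K_m}.
\]
This is an $\cH$-module. The reflection $\iota$ acts on it, by $w_m$ on $\pi^{K_m}$. This action is semilinear for the automorphism $z_{n+1}\mapsto z_{n+1}^{-1}$ of $\cH$, which we also call $\iota$. For $f\neq0$ in $M$, let $m(f)$ be the largest level at which $f$ has a non-zero component.

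Let $\tau_z$ be the unramified principal series of $\GL_{n+1}(F)$ with parameters $z_i$. Let $J(z)$ be the representation of $\widetilde G$ induced from its Whittaker model through the stabilizer of $E_{n+1}$. Its spherical vector, as a function on $\cX$, is
\[
\Phi_z(uL_\mu)=\ee(u)^{-1}\,q^{-\sum_i(n+1-i)\mu_i}\,s_\mu(z),\qquad u\in U'.
\]
Here $s_\mu$ is the Schur function if $\mu_1\geq\dots\geq\mu_{n+1}$, and is zero otherwise.

The Rankin--Selberg integral for $\SO_{2n+1}\times\GL_{n+1}$ is $\int_{U\backslash G}W(g)\Phi(g)\,dg$, for $\Phi\in J(z)$. It converges absolutely if all $|z_i|<q^{1/2}$. Indeed, $W|_T$ is supported in a translate of the dominant cone and is bounded by $\delta_B^{1/2}$ times a polynomial in the valuations, while $\delta_{B'}^{1/2}\delta_B^{-1/2}=\prod|t_i|^{1/2}$ on $T$. The integral induces a linear form $Z(\cdot,z)$ on $M$, with
\[
Z(v,z)=\int_{U\backslash G}W_v(g)\Phi_z(gL^m)\,dg\quad(v\in\pi^{K_m}),\qquad
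Z(hf,z)=h(z)Z(f,z)\quad(h\in\cH).
\]
We put
\[
P(f,z)=Z(f,z)\prod_{i<j}(1-q^{-1}z_iz_j)^{-1}\prod_iL(\tfrac12,\phi\otimes z_i)^{-1},
\]
where $z_i$ also denotes the unramified character with value $z_i$ at $\p$. This function is symmetric in the $z_i$.

\begin{lem}\label{lem:lead}
Let $f\neq0$ and $m=m(f)$. In the expansion of $P(f,z)$, every variable has exponents at least $-m/2$, and the exponent $-m/2$ of $z_{n+1}$ occurs.
\end{lem}
\begin{proof}
It suffices to prove this for $Z(f,z)$. Let $L=u'L_\mu$ have level $m'$, with $u'\in U'$. Then $u'^{-1}x_L=x_L+e$ with $e\in E_n$, and so both $x_L$ and $e$ lie in $L_\mu$. Hence $2|\mu_{n+1}|\leq m'$. This gives the first assertion.

Suppose that $2|\mu_{n+1}|=m'$. Then $x_L$ is primitive in $L_\mu\cap\langle e_{n+1},f_{n+1}\rangle$, so this plane contains an isotropic vector $y$ with $(x_L,y)=c$. The transvection
\[
k:\ b\mapsto b+c^{-1}(b,y)e-c^{-1}(b,e)y
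\]
lies in $U'$, preserves $L_\mu$, and sends $x_L$ to $x_L+e$. Thus $u'k\in U$, and $L\in UL_\mu$.

Let $v$ be the component of $f$ of level $m$. By the last paragraph, the coefficient of $z_{n+1}^{-m/2}$ in $Z(f,z)$ is
\[
\sum_\alpha c_\alpha W_v(\p^\alpha)\,s_{(\alpha_1-m/2,\dots,\alpha_n-m/2)}(z_1,\dots,z_n),\qquad c_\alpha>0,
\]
where $\alpha_1\geq\dots\geq\alpha_n\geq0$. The function $W_v(\p^\alpha)$ vanishes for all other $\alpha$. So this sum is not zero, by Lemma~\ref{lem:gen}.
\end{proof}

\begin{lem}\label{lem:fe}
(i) Each $P(f,z)$ is a regular function on $\widehat T$, and
\begin{equation}\label{eq:fe}
P(\iota^{n+1}f,z^{-1})=c_\pi\,\zeta^{2a+\kappa}P(f,z),
\end{equation}
where $c_\pi\in\C^\times$ and the integer $\kappa$ does not depend on $\pi$.

(ii) Let $\Omega=\{z\in\widehat T\ |\ |z_i|\leq1\text{ for all }i\}$. For every $z\in\Omega$ there is an $f$ with $P(f,z)\neq0$.
\end{lem}
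\begin{proof}
(i) For unitary $z$ we use Soudry's functional equation \cite{Sou1}. By \cite{Sou2}, \cite{Kap} and \cite{JiS1}, its $\gamma$-factor is
\[
\gamma(\tfrac12,\phi\otimes\tau_z,\ee)=\ep(\phi)^{n+1}\zeta^{2a}\prod_i\frac{L(\frac12,\phi\otimes z_i^{-1})}{L(\frac12,\phi\otimes z_i)},
\]
up to a constant and a power of $\zeta$ that depends only on the normalization of the data. By the Gindikin--Karpelevich formula, the normalized intertwining operator takes $\Phi_z\prod_{i<j}(1-q^{-1}z_iz_j)^{-1}$ to the same expression at $z^{-1}$, composed with $\iota^{n+1}$. This gives (\ref{eq:fe}) on the compact torus. By Lemma~\ref{lem:lead}, the exponents are bounded above on the left and below on the right. So both sides are finite sums.

(ii) We may assume that $|z_1|\leq\dots\leq|z_{n+1}|\leq1$. Then the principal series of the adjoint group $\widetilde G$ with parameter $z$ is generated by its spherical vector \cite{Kat}. Hence $\Phi_z$ generates its quotient $J(z)$.

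The group $G$ is transitive on the $\widetilde G$-orbit of $E_{n+1}$, and the stabilizer acts on $E_{n+1}$ through the mirabolic group. The Kirillov model of $\tau_z$ contains all functions of compact support. So the restrictions to $G$ of the elements of $J(z)$ include the compact induction of $\ee^{-1}$ from $U$. Therefore $Z(\cdot,z)\neq0$. The factors defining $P$ have neither zeros nor poles on $\Omega$.
\end{proof}

\begin{thm}\label{thm:temp}
Let $\phi$ be any $L$-parameter of $G$. If $\chi\neq1$, then $D(I(\phi,\chi))=0$. Moreover,
\[
D(I(\phi,1))=\frac{(1+X)X^{a(\phi)}}{(1-X)(1-X^2)^n},\qquad
D^w(I(\phi,1))=\frac{\ep(\phi)X^{a(\phi)}}{(1-X^2)^n}.
\]
\end{thm}
\begin{proof}
Deform the real exponents of $\phi$ to zero. This preserves $a(\phi)$ and $\ep(\phi)$. The resulting tempered induced representation has one generic constituent if $\chi=1$, and none otherwise. By Remark~\ref{rem:deform} and Lemma~\ref{lem:gen}, it suffices to treat a tempered generic $\pi$.

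By Lemmas~\ref{lem:lead} and \ref{lem:fe}, $P$ embeds $M$ in $\C[\widehat T]$. So $M$ is a non-zero, finitely generated, torsion-free $\cH$-module. For general $z$, the fibre of $C_c(\cX)$ at $z$ is a principal series that is irreducible under $\SO(V')$. By multiplicity one for $(\SO(V'),G)$, the fibre of $M$ at $z$ has dimension at most one. Hence $M$ has rank one.

We may therefore identify $M$ with an ideal $\mathfrak a$ of $\cH$ whose zero set has codimension at least two. This ideal is unique, so it is $\iota$-stable. We have $P(f,z)=R(z)f(z)$ for a rational function $R$, which is regular because of the codimension. By Lemma~\ref{lem:fe} (ii), neither $R$ nor $\mathfrak a$ has a zero in $\Omega$. Every point of $\widehat T$ is conjugate to a point of $\Omega$ under the Weyl group and $\iota$. So $\mathfrak a=\cH$. Let $f_0$ be the generator $1$. Then $\iota f_0=\pm f_0$ and $R=P(f_0,\cdot)$.

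By (\ref{eq:fe}), $R$ has no zero in $\Omega^{-1}$ either. Thus, for each unitary $z$, the function $t\mapsto R(t^2z)$ has no zero on $\C^\times$ and is a monomial. It follows that $R$ is homogeneous. Then it has no zero at all, and being symmetric it is a constant multiple of some $\zeta^j$. Equation (\ref{eq:fe}) gives $j=-a-\kappa/2$. Now Lemma~\ref{lem:lead} shows that
\[
m(hf_0)=a+\kappa/2+\deg h\qquad(0\neq h\in\cH).
\]
For unramified $\pi$, both $a$ and the least level are zero. So $\kappa=0$.

Consequently $\pi^{K_m}$ is isomorphic to the graded piece of $\cH$ of degree $m-a$. This gives the formula for $D$. By \cite[Theorem A (2)]{Ch1}, $w_a$ acts on the line $\pi^{K_a}$ by $\ep(\phi)$. The automorphism $\iota$ exchanges the half-spin characters and fixes the other generators of $\cH$. This gives the formula for $D^w$.
\end{proof}

\section{Non-tempered case}
In view of (\ref{eq:endo}) and Theorem~\ref{thm:temp}, the fixed vectors in $\Pi_\psi$ are governed by the polynomials
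\[
E(\psi)=\sum_\phi n(\psi,\phi)X^{a(\phi)},\qquad
E^w(\psi)=\sum_\phi n(\psi,\phi)\ep(\phi)X^{a(\phi)}.
\]
We compute them on $\GL_{2n}(F)$. The idea of reading root numbers from twisted traces on newforms appears in \cite{DG}.

We call $\psi$ \emph{bad} if it has a summand $\phi_j\boxtimes S_{d_j}$ in which $d_j\geq2$ and $\phi_j$ is not an unramified character. We call $\psi$ \emph{special} if
\begin{equation}\label{eq:special}
\psi=\phi_0\oplus(1\boxtimes S_d)\oplus\bigoplus_j\chi_j\boxtimes S_{d_j},
\end{equation}
where $\phi_0$ is a tempered $L$-parameter, $d\geq0$ is even, the $d_j\geq3$ are odd and the $\chi_j$ are unramified characters. In that case we put
\[
a=a(\phi_0),\qquad\ep=\ep(\phi_0),\qquad b=\tfrac12\sum_j(d_j-1),\qquad r=n-b-d/2 .
\]

\subsection{General linear groups}
Let $K'_m\subset\GL_l(\ri)$ consist of the matrices whose last row is $(0,\dots,0,1)$ modulo $\mi^m$. For a representation $\pi$ of $\GL_l(F)$ put $\cM(\pi)=\bigoplus_m\pi^{K'_m}$, and let $h(\pi)$ be the Hilbert series of $\cM(\pi)$. The following lemma is essentially contained in \cite{AKY}.

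\begin{lem}\label{lem:h}
If $\psi$ is bad, then $h(\pi_\psi)=0$. If $\psi$ is special, then $h(\pi_\psi)=X^a(1-X)^{-u}$, where $u=2r$ for $d=0$ and $u=2r+1$ for $d>0$.
\end{lem}
\begin{proof}
By \cite{JPSS1}, \cite{Jac}, \cite{Ree} and Remark~\ref{rem:deform}, the standard module with parameter $\phi$ has $h=X^{a(\phi)}(1-X)^{-\dim\phi}$. So $h$ is multiplicative under parabolic induction. An unramified character of $\GL_l(F)$ has $h=(1-X)^{-1}$. This proves the second assertion.

Consider the Speh representation attached to $(\rho\otimes S_k)\boxtimes S_l$ with $l\geq2$. By Tadi\'c's formula \cite{Tad}, its series is $\det(h_{k+j-i})_{1\leq i,j\leq l}$. Here $h_t$ is the series attached to $\rho\otimes S_t$ for $t\geq1$, while $h_0=1$ and $h_t=0$ for $t<0$. If $\rho$ is ramified, then $h_t=h_1^t$ for $t\geq0$. If $\rho$ is an unramified character, then $h_t=X^{t-1}(1-X)^{-t}$ for $t\geq1$. So the first two rows are proportional, unless $\rho$ is an unramified character and $k=1$.
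\end{proof}

Now let $\pi$ be $I_\phi$ or $\pi_\psi$. Its central character is trivial. Put $H=\GL_{2n-1}(F)$ and $\eta=\mathrm{diag}(\p,\dots,\p,1)$. For $0\leq i\leq2n-1$, let $T_i$ be the spherical Hecke operator of $H$ attached to $\mathrm{diag}(\p^{-1}1_i,1_{2n-1-i})$. We scale it so that its Satake transform is the $i$-th elementary symmetric function of the inverse parameters. It maps $\pi^{K'_m}$ to $\pi^{K'_{m+1}}$. So $\cM(\pi)$ is a graded module over $S=\C[T_0,\dots,T_{2n-1}]$. The operator $T_0$ is the inclusion, and $T_{2n-1}=\pi(\eta^{-1})$.

The module $I_\phi$ embeds in its Whittaker model, and even in its Kirillov model \cite{JS}. Put $(A_0W)(g)=W(J\,{}^tg^{-1})$, where $J$ is antidiagonal with alternating entries $\pm1$. This operator descends to $\pi_\psi$. Let $A$ act on $\pi^{K'_m}$ by $\pi(\eta^{-m})A_0$. Then
\[
A^2=1,\qquad AT_i=T_{2n-1-i}A .
\]
The trace of $A$ on $\pi^{K'_m}$ is the value of the twisted character in (\ref{eq:tw}) on a test function independent of $\pi$. Let $h^A(\pi)$ be the generating series of these traces.

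\begin{lem}\label{lem:std}
The $S$-module $\cM(I_\phi)$ is free on a vector $v_0$ of degree $a(\phi)$, and $Av_0=\ep(\phi)v_0$. Hence $h^A(I_\phi)=\ep(\phi)X^{a(\phi)}(1-X^2)^{-n}$.
\end{lem}
\begin{proof}
Let $v_0$ span the piece of degree $a(\phi)$, so that $Av_0=cv_0$ for a scalar $c$. Take the Rankin--Selberg integral of $v_0$ at $s=\frac12$ against the spherical Whittaker function of $H$ with parameters $z_i$, and divide by $\prod_iL(\frac12,\phi\otimes z_i)$. By \cite{JPSS2} the result is a polynomial $P_0(z)$, with no negative exponents. It is not zero, because the Kirillov function of $v_0$ is not zero.

The integral turns each $T_i$ into multiplication by the $i$-th elementary symmetric function of $z$. So $S\to Sv_0$ is injective, and comparing Hilbert series gives $Sv_0=\cM(I_\phi)$. The functional equation of \cite{JPSS2} reads $cP_0(z^{-1})=\ep(\phi)^{2n-1}P_0(z)$. Therefore $P_0$ is constant and $c=\ep(\phi)$.
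\end{proof}

\begin{lem}\label{lem:Ew}
If $\psi$ is bad, then $E^w(\psi)=0$. If $\psi$ is special, then $E^w(\psi)$ equals $\ep X^a(1-X^2)^b$ for $d=0$, and $\ep X^a(1-X^2)^{b+d/2}/(1-X)$ for $d>0$.
\end{lem}
\begin{proof}
By (\ref{eq:tw}) and Lemma~\ref{lem:std}, $E^w(\psi)=(1-X^2)^nh^A(\pi_\psi)$. So the bad case follows from Lemma~\ref{lem:h}.

Let $\psi$ be special. The module $\cM(\pi_\psi)$ is a quotient of $\cM(I_{\phi_\psi})$, so it is cyclic. Its piece of degree $a+1$ is a quotient $\mathcal U$ of $\bigoplus\C T_i$ of dimension $u$. The Hilbert series in Lemma~\ref{lem:h} forces $\cM(\pi_\psi)=\mathrm{Sym}(\mathcal U)v_0$. We identify a linear form $t$ on $\mathcal U$ with the polynomial $Q_t(y)=\sum t(T_i)y^i$. The involution $A$ acts on these polynomials by reversing the coefficients.

For each summand $\chi\boxtimes S_l$ of $\psi$ with $l\geq2$, take the $l-1$ numbers
\[
\chi(\p)q^{(l-2)/2},\ \chi(\p)q^{(l-4)/2},\ \dots,\ \chi(\p)q^{(2-l)/2}.
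\]
Together they form a multiset $\mathcal B$ with $2n-u$ elements. It is stable under inversion, and its product is $1$. Thus $Q_0(y)=\prod_{\beta\in\mathcal B}(1+\beta y)$ is palindromic. We claim that every $Q_t$ is divisible by $Q_0$.

The operators $T_0$ and $T_{2n-1}$ are injective, so it suffices to treat the dense set of $t$ with $t(T_0)t(T_{2n-1})\neq0$. Every vector fixed by $\GL_{2n-1}(\ri)$ lies in $\pi_\psi(\eta^k)\pi_\psi^{K'_m}$ for some $k$ and $m$. Hence $t$ extends to a Hecke eigenfunctional on the space of these vectors. So $\pi_\psi|_H$ has an irreducible unramified subquotient $\sigma$ such that $Q_t$ is proportional to $\prod(1+\sigma_i^{-1}y)$, where the $\sigma_i$ are its Satake parameters.

By \cite{BZ}, $\pi_\psi|_H$ has a filtration whose pieces are induced from $\nu^{1/2}\pi_\psi^{(k)}$ and a Gelfand--Graev representation. The only non-zero derivatives of $\chi\circ\det_l$ are itself and $\nu^{-1/2}\chi\circ\det_{l-1}$. By the Leibniz rule, the cuspidal support of every constituent of $\nu^{1/2}\pi_\psi^{(k)}$ contains $\mathcal B$. So that of $\sigma$ does too, which proves the claim.

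By dimension, the $Q_t$ are exactly the products of $Q_0$ with the polynomials of degree less than $u$. So $A$ has the eigenvalue $1$ on $\mathcal U$ with multiplicity $\lceil u/2\rceil$, and $-1$ with multiplicity $\lfloor u/2\rfloor$. This gives
\[
h^A(\pi_\psi)=\ep X^a(1-X)^{-\lceil u/2\rceil}(1+X)^{-\lfloor u/2\rfloor}. \qedhere
\]
\end{proof}

\subsection{Fixed vectors in Arthur packets}

\begin{lem}\label{lem:E}
If $\psi$ is bad, then $E(\psi)=0$. If $\psi$ is special, then $E(\psi)$ equals $X^a(1-X^2)^b$ for $d=0$, and $X^a(1-X^2)^{b+d/2}/(1+X)$ for $d>0$.
\end{lem}
\begin{proof}
Write $\psi=\psi_1\oplus\psi_2$, where $\psi_1$ collects the summands on which $W_F$ acts trivially. The cuspidal support of $\psi_1$ consists of real powers of $\nu$, and that of $\psi_2$ contains none.

For representations $\rho_1,\rho_2$ with these supports, induction preserves irreducible and standard modules, and the intertwining operator $\rho_1\times\rho_2\to\rho_2\times\rho_1$ is a functorial isomorphism. So actions of the outer automorphism on $\rho_1$ and $\rho_2$ induce one on $\rho_1\times\rho_2$. This construction respects the Whittaker normalizations up to a local coefficient, which depends only on the cuspidal supports. Since $n(\psi,\phi_\psi)=1$, we get $n(\psi,\phi_1\oplus\phi_2)=n(\psi_1,\phi_1)n(\psi_2,\phi_2)$. Thus $E(\psi)=E(\psi_1)E(\psi_2)$.

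For an unramified character $\chi$ we have $\ep(\chi\otimes S_k)=(-\chi(\p))^{k-1}$ and $a(\chi\otimes S_k)=k-1$. For ramified $\rho$, the factor $\ep(\rho\otimes S_k)$ depends only on the cuspidal support. The factors of two mutually dual unramified summands cancel. It follows that $\ep(\phi_1)=(-1)^{a(\phi_1)}$ for all $\phi_1$ that occur, and that $\ep(\phi_2)$ is the same for all $\phi_2$ that occur. Therefore
\[
E(\psi_1)(X)=E^w(\psi_1)(-X),\qquad E(\psi_2)=\ep(\phi_{\psi_2})E^w(\psi_2).
\]
Now apply Lemma~\ref{lem:Ew} to $\psi_1$ and $\psi_2$.
\end{proof}

\begin{thm}\label{thm:packet}
Let $\psi$ be an Arthur parameter of $G$.

(i) If $\psi$ is bad, then no member of $\Pi_\psi$ has a non-zero $K_m$-fixed vector, for any $m$.

(ii) Let $\psi$ be special, as in (\ref{eq:special}). Only members with $\langle\cdot,\pi\rangle=1$ have such vectors. Put $\Pi=\bigoplus_{\pi\in\Pi_\psi}\pi$ and $C=X^a(1-X)^{-1}(1-X^2)^{-r}$. Then
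\[
\begin{array}{lll}
D(\Pi)=(1+X)C,\quad&D^w(\Pi)=\ep(1-X)C\quad&\text{if }d=0,\\[2pt]
D(\Pi)=C,&D^w(\Pi)=\ep C&\text{if }d>0.
\end{array}
\]
\end{thm}
\begin{proof}
By (\ref{eq:endo}) and Theorem~\ref{thm:temp},
\[
\sum_\pi\langle s_\psi s,\pi\rangle D(\pi)=\frac{(1+X)E(\psi_+)E(\psi_-)}{(1-X)(1-X^2)^n},\qquad
\sum_\pi\langle s_\psi s,\pi\rangle D^w(\pi)=\frac{E^w(\psi_+)E^w(\psi_-)}{(1-X^2)^n}.
\]
If $\psi$ is bad, take $s=s_\psi$. One of $\psi_\pm$ is bad, so $\sum D(\pi)=0$. The coefficients are non-negative, and (i) follows.

If $\psi$ is special, so are $\psi_\pm$, and Lemmas~\ref{lem:Ew} and \ref{lem:E} show that the right hand sides do not depend on $s$. Fourier inversion on the component group gives (ii).
\end{proof}

\section{Explicit cohomology of $\cF_g$}
We now turn to the global problem, and change notation. Put $N=g-1$. Let $\Lambda$ be the orthogonal sum of two hyperbolic planes, two copies of $E_8$ and $\langle2N\rangle$. It has signature $(19,2)$. Put $V=\Lambda\otimes\Q$ and $G=\SO(V)$. Let $K_\infty=\SO(19)\times\SO(2)$, so that $\mathcal D=G(\R)/K_\infty$ is the space of oriented negative planes.

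By the Torelli theorem, $\cF_g$ is the quotient of $\mathcal D$ by the isometries of $\Lambda$ that act trivially on $\Lambda^\vee/\Lambda$. The element $-1$ acts trivially on $\mathcal D$. So we may use instead the elements of $\SO(\Lambda)$ that act by $\pm1$ on $\Lambda^\vee/\Lambda$.

The lattice $\Lambda\otimes\Z_p$ is the sum of ten hyperbolic planes and $\langle2N\rangle$. Let $K=\prod_pK_{v_p(N)}$ and $w=(w_{v_p(N)})_p$, and put $K^+=K\cup Kw$. Strong approximation gives
\[
\cF_g=G(\Q)\backslash\mathcal D\times G(\A_f)/K^+ .
\]
By \cite{BC},
\begin{equation}\label{eq:L2}
H^*_{(2)}(\cF_g)=\bigoplus_{\pi\subset L^2_{\rm disc}}H^*(\mathfrak g,K_\infty;\pi_\infty)\otimes\pi_f^{K^+}.
\end{equation}
This space is the intersection cohomology of the Baily--Borel compactification (\cite{Loo}, \cite{SS}). Its natural map to $H^j(\cF_g)$ respects Hodge types and has image $W_jH^j(\cF_g)$ (\cite{HZ}, \cite{Dur}). It is bijective for $j\leq17$, since the boundary has codimension $18$.

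Let $\Delta_w$ be the cuspidal representation of $\mathrm{PGL}_2$ attached to the level one cusp form of weight $w+1$, for $w=11,15,17$. Its root number is $+1$, $+1$, $-1$ respectively.

\begin{defn}
A \emph{block} $\beta$ is one of the following.

(a) A cuspidal representation $\tau=\tau[1]$ of some $\GL_{2l}$ over $\Q$, of symplectic type, whose infinitesimal character is $\{\pm(2i-1)/2\}$ with $i$ in an $l$-element subset of $\{1,\dots,10\}$.

(b) One of $\Delta_{11}[3]$, $\Delta_{11}[5]$, $\Delta_{11}[7]$, $\Delta_{11}[9]$, $\Delta_{15}[3]$, $\Delta_{15}[5]$, $\Delta_{17}[3]$.

(c) $[d]=1[d]$, with $d$ even and $2\leq d\leq20$.

Let $I(\beta)$ be the set of $i\geq1$ such that $(2i-1)/2$ occurs in the infinitesimal character of $\beta$. A \emph{K3 parameter} is a formal sum $\psi$ of blocks such that the sets $I(\beta)$ partition $\{1,\dots,10\}$.
\end{defn}

Thus $I([d])=\{1,\dots,d/2\}$, and $I(\Delta_w[d'])$ is the interval of length $d'$ centred at $(w+1)/2$. A K3 parameter has at most one block $[d]$. We put $d=0$ if it has none.

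For a block $\tau$ of type (a), let $\ep_f(\tau)$ be the product of its root numbers at the finite places. Its root number at infinity is $(-1)^{\sum_{i\in I(\tau)}i}$. For a block $\beta=\tau[d']$ of $\psi$ of type (a) or (b), put
\[
\sg(\beta)=(-1)^{\sum_{i\in I(\beta)}i}\,\ep(\tfrac12,\tau)^{\min(d,d')}.
\]
Explicitly:
\begin{itemize}
\item $\sg(\tau)=\ep_f(\tau)$ for a block of type (a), if $d>0$;
\item $\sg(\Delta_{11}[d'])=\sg(\Delta_{15}[d'])=1$ for $d'\geq3$;
\item $\sg(\Delta_{17}[3])=-1$ if $d\leq2$, and $\sg(\Delta_{17}[3])=1$ if $d\geq4$.
\end{itemize}
If $d>0$, define $\sg([d])$ by requiring the product of all the signs to be $-1$.

Let $N_\psi$ and $\ep^f_\psi$ be the products of the conductors and of the signs $\ep_f(\tau)$ over the blocks of type (a). Let $r$ be the sum of the numbers $l$ over the blocks of type (a), plus the number of blocks of type (b). Put $B(j)=\binom{\lfloor j/2\rfloor+r}{r}$ for $j\geq0$, and $B(-1)=0$. If $N_\psi\nmid N$, put $m(\psi,N)=0$. Otherwise put $j_p=v_p(N/N_\psi)$ and
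\[
m(\psi,N)=
\begin{cases}
\frac12(1+\ep^f_\psi)\prod_pB(j_p)&(d>0),\\[4pt]
\frac12\prod_p\bigl(B(j_p)+B(j_p-1)\bigr)+\frac12\ep^f_\psi\prod_p\bigl(B(j_p)-B(j_p-1)\bigr)&(d=0).
\end{cases}
\]

Lastly, for a block $\beta=\tau[d']$ of any type, let $H(\beta)$ be the bigraded space with one line of type $(p,q)$ whenever $(p-q)/2$ occurs in the infinitesimal character of $\tau$ and $p+q\in\{20-d',22-d',\dots,18+d'\}$.

\begin{thm}\label{thm:coh}
For every $g\geq2$ there is an isomorphism of bigraded spaces
\[
H^*_{(2)}(\cF_g)\simeq\bigoplus_\psi H(\beta_\psi)^{\oplus m(\psi,\,g-1)},
\]
where $\psi$ runs over the K3 parameters that have exactly one block $\beta_\psi$ of sign $-1$.
\end{thm}
\begin{proof}
The group $G$ is split at all primes. So Ta\"ibi's theorem \cite{Tai} applies to the representations in (\ref{eq:L2}). They are described by parameters $\psi=\bigoplus\tau_k[d_k]$, with $\tau_k$ cuspidal and self-dual, whose infinitesimal character is $\{\pm\frac12,\dots,\pm\frac{19}2\}$. A member $\pi$ of the global packet occurs, with multiplicity one, exactly when $\prod_v\langle\cdot,\pi_v\rangle$ equals Arthur's character $\epsilon_\psi$. The $\tau_k$ are regular algebraic up to twist, hence tempered at all primes \cite{Car}.

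Suppose that $\pi_f^K\neq0$. By Theorem~\ref{thm:packet} (i), every $\tau_k$ with $d_k\geq2$ is unramified at all primes. Its motivic weight is at most $20-d_k\leq18$. By \cite[Theorem F]{CL}, the only algebraic cuspidal representations of level one in this range are $1$, $\Delta_{11}$, $\Delta_{15}$ and $\Delta_{17}$. So $\psi$ is a K3 parameter.

Every $\psi_p$ is then special, with the integers $d$ and $r$ defined above. By Theorem~\ref{thm:packet} (ii), all the characters $\langle\cdot,\pi_p\rangle$ are trivial. The same theorem gives the trace of $(1+w)/2$ on the $K$-fixed vectors of the finite part of the packet. This trace is $m(\psi,N)$, because $\sum_jB(j)X^j=(1-X)^{-1}(1-X^2)^{-r}$.

It remains to examine the real place, where the packet is that of Adams and Johnson (see \cite[Section 3]{Tai} and \cite{MR}). For a block $\beta=\tau[d']$ of type (a) or (b), divide $I(\beta)$ into intervals of length $d'$, one for each positive entry of the infinitesimal character of $\tau$. Keep $I([d])$ as one interval. The packet has one member $\pi_J$ for each interval $J$. It is cohomologically induced from the Levi subgroup whose only non-compact factor, $\mathrm U(d'-1,1)$ or $\SO(d-1,2)$, is the one attached to $J$. By \cite{VZ}, the cohomology groups of the $\pi_J$ with $J\subset I(\beta)$ add up to $H(\beta)$.

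Write $V_\R$ as the sum of a positive line and ten definite planes, with signs $\eta_1,\dots,\eta_{10}$. The corresponding discrete series has the character $i\mapsto(-1)^i\eta_i$. The character of $\pi_J$ is the restriction of this one, when the negative plane is placed in $J$. So, if $s_\beta$ acts by $-1$ on $\beta$ and trivially on the other blocks,
\[
\langle s_\beta,\pi_J\rangle=(-1)^{\sum_{i\in I(\beta)}i}\times
\begin{cases}-1&(J\subset I(\beta)),\\ \phantom{-}1&(J\not\subset I(\beta)).\end{cases}
\]
On the other hand, for the $k$-th block we have
\[
\epsilon_\psi(s_\beta)=\prod_{l\neq k}\ep(\tfrac12,\tau_k\times\tau_l)^{\min(d_k,d_l)}
\]
by \cite[Section 8.3]{CL}. The factors with both representations symplectic are $1$ by \cite[Theorem 1.5.3]{Art}. Since $\prod_\beta\epsilon_\psi(s_\beta)=1$ and $1+\dots+10$ is odd, we get
\[
\sg(\beta)=(-1)^{\sum_{i\in I(\beta)}i}\epsilon_\psi(s_\beta)
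\]
for every block, including $[d]$. So $\pi_J\otimes\pi_f$ occurs exactly when the block containing $J$ has sign $-1$ and all the others have sign $1$.
\end{proof}

\begin{rem}
For $g=2$ the blocks of type (a) that matter have level one. They are $\Delta_{11}$, $\Delta_{15}$, $\Delta_{17}$, $\Delta_{19}$ and $\Delta_{19,7}$, in the notation of \cite{CL}. The numbers of parameters with $d=20,18,\dots,2$ are $1,1,1,2,1,2,2,2,1,1$. So the $L^2$-Betti numbers in degrees $0,2,\dots,18$ are
\[
1,\ 2,\ 3,\ 5,\ 6,\ 8,\ 10,\ 12,\ 13,\ 14.
\]
They agree with the ranks of the Chow groups of $\cF_2$ of codimension at most $9$ found in \cite{COP}.
\end{rem}

\begin{cor}\label{cor:odd}
Parts (2) and (3) of Theorem~\ref{thm:main} hold.
\end{cor}
\begin{proof}
Blocks of type (c) contribute in even degrees, and blocks of type (a) in degree $19$. The only block of type (b) that can have sign $-1$ is $\Delta_{17}[3]$. It contributes the types $(17,0)$, $(18,1)$, $(19,2)$ and their conjugates.

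For the non-vanishing, let $f_4=\eta(z)^4\eta(5z)^4$ and $f_8=\eta(z)^8\eta(2z)^8$. Let $f_6=q-10q^2-14q^3+\cdots$ be the rational newform of weight $6$ and level $7$. All three have Atkin--Lehner eigenvalue $+1$. The K3 parameter
\[
\psi=\Delta_{17}[3]\oplus\Delta_{11}[3]\oplus f_8\oplus f_6\oplus f_4\oplus[2]
\]
has $N_\psi=70$ and $\ep^f_\psi=1$, and its only block of sign $-1$ is $\Delta_{17}[3]$. So $m(\psi,N)>0$ whenever $70\mid N$.
\end{proof}

\section{Noether--Lefschetz classes}
In this last section we show that the classes of even degree come from special cycles. Let $\pi$ be a representation that contributes to (\ref{eq:L2}) in even degree. Its parameter is $\psi=\psi'\oplus[d]$ with $\beta_\psi=[d]$. Put $k=10-d/2$. The cohomology of $\pi_\infty$ is spanned by a class of type $(k,k)$ and its products with the powers of $\lambda$. If $k=0$, then $\pi$ is trivial. So we assume that $1\leq k\leq9$.

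Let $V_0=V$, and let $V_1$, $V_2$ be obtained by removing one or two hyperbolic planes. Put $G_b=\SO(V_b)$ and $x_b=(d-2b-1)/2$. Let $P_1$ and $P_2$ be the maximal parabolic subgroups of $G$, with Levi subgroups $\GL_1\times G_1$ and $\GL_2\times G_2$. The group $G_2(\R)$ is compact.

\begin{lem}\label{lem:chain}
There are an integer $c\in\{0,1,2\}$ with $2c\leq d$ and irreducible square integrable automorphic representations $\pi_b$ of $G_b$, for $0\leq b\leq c$, with the following properties.

(i) $\pi_0=\pi$, and $\pi_c$ is cuspidal.

(ii) $\pi_b$ has the Satake parameters of $\psi'\oplus[d-2b]$.

(iii) For $b<c$, the constant term gives an embedding $\pi_b\hookrightarrow\Ind(|\cdot|^{-x_b}\otimes\pi_{b+1})$.
\end{lem}
\begin{proof}
Suppose that $\pi$ is not cuspidal. We claim that its constant term along $P_1$ is not zero. Otherwise $\pi$ embeds in a representation induced from $\tau|\det|^{-s}\otimes\pi'$ on $P_2$, with $\tau$ unitary cuspidal and $s>0$. The infinitesimal character of $\pi$ is regular and half-integral, so $\tau_\infty$ is a discrete series. Also $\pi'_\infty$ is tempered. Hence the Langlands data of $\pi_\infty$ lie on $P_2$. But by \cite[Theorem 6.16]{VZ} they lie on $P_1$ if $d=2$, and on the minimal parabolic subgroup if $d\geq4$. This proves the claim.

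Let $p\nmid N$. Then $\pi_p$ is a subquotient of a representation induced from unitary characters of general linear groups of odd size and the trivial representation of $\SO_{d+1}(\Q_p)$. Consider any exponent of the Jacquet module of $\pi_p$ along the Borel subgroup. By the geometric lemma, its entries with non-integral real part are
\begin{equation}\label{eq:exp}
\nu^{-(d-1)/2},\ \nu^{-(d-3)/2},\ \dots,\ \nu^{-1/2},\quad\text{in this order.}
\end{equation}

Each character of $\GL_1$ that occurs in a constant term of $\pi$ has real part in $\frac12+\Z$, in view of the infinitesimal character. By (\ref{eq:exp}), the only such character along $P_1$ is $|\cdot|^{-x_0}$. If the constant term along the minimal parabolic subgroup is not zero, then $d\geq4$ and its exponent is $(|\cdot|^{-x_0},|\cdot|^{-x_1})$.

So the forms on $G_1$ that occur in the constant term along $P_1$ are square integrable, by Langlands' criterion \cite{MW}. Take the leading coefficient of the logarithmic terms, and project to an irreducible summand. This gives $\pi_1$. If $\pi_1$ is not cuspidal, its constant term gives $\pi_2$ in the same way.
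\end{proof}

We recall three results on the theta correspondence. Let $\pi_*$ be an irreducible cuspidal representation of $\SO(V_*)$, where $\dim V_*=m$ is odd.

(T1) (\cite{Moe1}, \cite{GJS}.) Suppose that the Eisenstein series induced from $|\cdot|^s\otimes\pi_*$ has a pole at $s=m/2-k>0$. Then some automorphic extension of $\pi_*$ to $\mathrm O(V_*)$ has a non-zero theta lift to $\Mp_{2j}$ for some $j\leq k$. The hypothesis holds if $m/2-k$ is the rightmost pole of the partial $L$-function $L^S(s,\pi_*)$.

(T2) (\cite{Moe1}, \cite{JiS2}.) The first non-zero lift is irreducible and cuspidal, and lifting back recovers the extension of $\pi_*$.

(T3) (\cite{Ral}.) Let $\Theta_b$ be the theta lift to $G_b$ of a cuspidal representation of $\Mp_{2k}$. The constant term maps $\Theta_b$ to $\Ind(|\cdot|^{-x_b}\otimes\Theta_{b+1})$, and every element of $\Theta_{b+1}$ arises in this way.

\begin{lem}\label{lem:theta}
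The representation $\pi$ is the theta lift of an irreducible cuspidal representation $\sigma$ of $\Mp_{2k}(\A)$.
\end{lem}
\begin{proof}
Put $s_0=\frac12\dim V_c-k=(d-2c+1)/2$. We first check the hypothesis of (T1) for $\pi_c$. If $c>0$, then $\pi_{c-1}$ is square integrable with cuspidal datum $|\cdot|^{-s_0}\otimes\pi_c$. It therefore consists of residues of the Eisenstein series at $s_0$ \cite{MW}.

If $c=0$, then $L^S(s,\pi)=L^S(s,\psi')L^S(s,[d])$. The second factor has its rightmost pole at $s_0\geq\frac32$. The first factor is entire, and we must show that it does not vanish at $s_0$. This is clear for the blocks of type (a). A block $\Delta_w[d']$ gives values $L^S(t,\Delta_w)$ with $t\in\frac12+\Z$ and $t\geq-\frac52$. For $t\neq\frac12$ these are not zero, by the Euler product and the functional equation. The central values of $\Delta_{11}$ and $\Delta_{15}$ are not zero, because the forms $\Delta$ and $\Delta E_4$ are positive on the imaginary axis. Finally, if $\Delta_{17}[3]$ occurs, then its sign is $1$. So $d\geq4$, and only values with $t\geq\frac32$ appear.

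Thus $\pi_c$ lifts to $\Mp_{2j}$ for some $j\leq k$. If $j<k$, the unramified correspondence would put an entry of absolute value $p^{s_0}$ in the Satake parameter of $\pi_c$ at almost all $p$. This contradicts Lemma~\ref{lem:chain} (ii), since the exponents coming from $\psi'$ are integers. So $j=k$, and (T2) gives a cuspidal $\sigma$ with $\Theta_c=\pi_c$. By (T3) and Langlands' criterion, each $\Theta_b$ with $b\leq c$ is square integrable.

We show by descending induction that $\Theta_b$ has an irreducible summand $\pi'_b$ with the same finite part and infinitesimal character as $\pi_b$. Given $\pi'_{b+1}$, (T3) gives a summand $\pi'_b$ that embeds in $\Ind(|\cdot|^{-x_b}\otimes\pi'_{b+1})$. The character $\nu^{-x_b}$ is not self-dual. So at each prime this induced representation has a unique irreducible subrepresentation \cite[Proposition 3.4]{AM}. By Lemma~\ref{lem:chain} (iii), $\pi'_b$ and $\pi_b$ have the same finite part.

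Now $\pi'_0$ has parameter $\psi$ and finite part $\pi_f$. By the proof of Theorem~\ref{thm:coh}, its real component is the member attached to $I([d])$. So $\pi'_0\simeq\pi$. By Howe duality (\cite{How}, \cite{GT}), all the summands of $\Theta_0$ are isomorphic. Since $\pi$ has multiplicity one, $\Theta_0=\pi$.
\end{proof}

\begin{prop}\label{prop:NL}
The image of $H^{2k}(\mathfrak g,K_\infty;\pi_\infty)\otimes\pi_f^{K^+}$ in $H^{2k}(\cF_g,\C)$ lies in $\NL^k\otimes\C$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:theta}, an extension of $\pi_\infty$ to $\mathrm O(19,2)$ is a quotient of the Fock space of polynomials on $(\C^{19}\oplus\C^2)\otimes\C^k$. The types of $\mathrm O(19)\times\mathrm O(2)$ in this space are pairs of partitions $(\alpha,\alpha')$ with at most $k$ rows each, and such a type has degree $|\alpha|+|\alpha'|$. It occurs in the joint harmonics exactly when $\alpha$ and $\alpha'$ together have at most $k$ rows \cite{AB}. By \cite{How}, a type of minimal degree in the quotient occurs in the joint harmonics, and the joint harmonics of this type have non-zero image.

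By \cite{VZ}, the lowest $K_\infty$-type $\mu$ of $\pi_\infty$ has highest weight $(2^k;0)$. The other highest weights are obtained by adding roots $(\epsilon_i;\pm1)$ with $i\leq k$. So the other types have degree at least $2k+2$. The extension of $\mu$ has $\alpha=(2^k)$, and $\alpha'$ is empty or $(1,1)$. Its degree is $2k$ or $2k+2$, which is minimal in both cases. As $\alpha$ has $k$ rows, $\alpha'$ must be empty. The joint harmonics of this type are the polynomials of degree $2k$ and type $\mu$.

In the Fock model, the Kudla--Millson form \cite{KM} is a non-zero multiple of
\[
\varphi_{KM}=\bigwedge_{j=1}^k\ \bigwedge_{l=1}^2\ \sum_{i=1}^{19}y_{ij}\,\omega_{il},
\]
where the $\omega_{il}$ form the standard basis of $\mathfrak p^*=(\C^{19}\otimes\C^2)^*$. Let $u_1,\dots,u_k$ span an isotropic subspace of $\C^{19}$. On the wedge product of a basis of $\langle u_1,\dots,u_k\rangle\otimes\C^2$, the form takes the value $\det((u_i,y_j))^2$, up to a non-zero constant. This polynomial is a joint harmonic of type $\mu$.

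Therefore some theta lift $\theta(\varphi_{KM}\otimes\varphi_f,F)$ with $F\in\sigma$ is a non-zero element of
\[
\mathrm{Hom}_{K_\infty}(\textstyle\bigwedge^{2k}\mathfrak p,\pi)=H^{2k}(\mathfrak g,K_\infty;\pi_\infty)\otimes\pi_f .
\]
The right hand side is irreducible under $G(\A_f)$, so these lifts span it. By averaging, its $K^+$-fixed part is spanned by lifts with $\varphi_f$ fixed by $K^+$.

Pass to a neat normal subgroup of $K^+$. Let $\xi$ be a closed form with compact support that pairs to zero with all products of special cycles and powers of $\lambda$ of total codimension $k$. By the theorem of Kudla and Millson (\cite{KM}, \cite{Kud}), the Fourier coefficients of $\int\theta(h,\varphi_{KM}\otimes\varphi_f)\wedge\xi$, as a function of $h\in\Mp_{2k}(\A)$, are such pairings. So this function vanishes, and hence $\int\theta(\varphi_{KM}\otimes\varphi_f,F)\wedge\xi=0$. By Poincar\'e duality, the class of the lift is a combination of those products. The images of special cycles in $\cF_g$ are Noether--Lefschetz cycles.
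\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (2) and (3) are Corollary~\ref{cor:odd}. By Theorem~\ref{thm:coh} and Proposition~\ref{prop:NL}, the image of $H^{2j}_{(2)}(\cF_g)$ in $H^{2j}(\cF_g,\C)$ lies in $\NL^j\otimes\C$. This image is $W_{2j}H^{2j}(\cF_g,\C)$, which contains all algebraic classes. This proves (1).

The variety $\cF_g$ has quotient singularities. So the space of holomorphic $j$-forms on a smooth projective model is the part of type $(j,0)$ of $W_jH^j(\cF_g)$. Now (4) follows from (1) and (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} J.~Adams and D.~Barbasch. Genuine representations of the metaplectic group. \emph{Compositio Math.} 113, 1998.
\bibitem{AGRS} A.~Aizenbud, D.~Gourevitch, S.~Rallis and G.~Schiffmann. Multiplicity one theorems. \emph{Ann. of Math.} 172, 2010.
\bibitem{Art} J.~Arthur. \emph{The endoscopic classification of representations}. AMS Colloq. Publ. 61, 2013.
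\bibitem{AL} A.~O.~L. Atkin and J.~Lehner. Hecke operators on $\Gamma_0(m)$. \emph{Math. Ann.} 185, 1970.
\bibitem{AGIKMS} H.~Atobe, W.~T. Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W. Shin. Local intertwining relations and co-tempered $A$-parameters of classical groups. Preprint, 2024.
\bibitem{AKY} H.~Atobe, S.~Kondo and S.~Yasuda. Local newforms for the general linear groups over a non-archimedean local field. \emph{Forum Math. Pi} 10, 2022.
\bibitem{AM} H.~Atobe and A.~M\'inguez. The explicit Zelevinsky--Aubert duality. \emph{Compos. Math.} 159, 2023.
\bibitem{AOY} H.~Atobe, M.~Oi and S.~Yasuda. Local newforms for generic representations of unramified odd unitary groups and Fundamental Lemma. arXiv:2206.09515.
\bibitem{BL} N.~Bergeron and Z.~Li. Tautological classes on moduli space of hyperk\"ahler manifolds. \emph{Duke Math. J.} 168, 2019.
\bibitem{BLMM} N.~Bergeron, Z.~Li, J.~Millson and C.~M{\oe}glin. The Noether--Lefschetz conjecture and generalizations. \emph{Invent. Math.} 208, 2017.
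\bibitem{BMM} N.~Bergeron, J.~Millson and C.~M{\oe}glin. Hodge type theorems for arithmetic manifolds associated to orthogonal groups. \emph{IMRN}, 2017.
\bibitem{BZ} I.~N. Bernstein and A.~V. Zelevinsky. Induced representations of reductive $p$-adic groups I. \emph{Ann. Sci. ENS} 10, 1977.
\bibitem{BC} A.~Borel and W.~Casselman. $L^2$-cohomology of locally symmetric manifolds of finite volume. \emph{Duke Math. J.} 50, 1983.
\bibitem{COP} S.~Canning, D.~Oprea and R.~Pandharipande. The Chow ring of the moduli space of degree 2 quasi-polarized K3 surfaces. Preprint, 2023.
\bibitem{Car} A.~Caraiani. Local-global compatibility and the action of monodromy on nearby cycles. \emph{Duke Math. J.} 161, 2012.
\bibitem{Cas} W.~Casselman. On some results of Atkin and Lehner. \emph{Math. Ann.} 201, 1973.
\bibitem{CL} G.~Chenevier and J.~Lannes. \emph{Automorphic forms and even unimodular lattices}. Springer, 2019.
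\bibitem{Ch1} Y.~Cheng. Local newforms for generic representations of $p$-adic $\SO_{2n+1}$: Uniqueness. arXiv:2510.03068.
\bibitem{Ch2} Y.~Cheng. Local newforms for generic representations of $p$-adic $\SO_{2n+1}$: Reduction. arXiv:2605.15678.
\bibitem{DG} R.~Dalal and M.~Gerbelli-Gauthier. Root number equidistribution for self-dual automorphic representations on $\GL_N$. Preprint, 2024.
\bibitem{Dur} A.~Durfee. Intersection homology Betti numbers. \emph{Proc. AMS} 123, 1995.
\bibitem{GS} W.~T. Gan and G.~Savin. Representations of metaplectic groups I. \emph{Compos. Math.} 148, 2012.
\bibitem{GT} W.~T. Gan and S.~Takeda. A proof of the Howe duality conjecture. \emph{J. AMS} 29, 2016.
\bibitem{GJS} D.~Ginzburg, D.~Jiang and D.~Soudry. Poles of $L$-functions and theta liftings for orthogonal groups. \emph{J. Inst. Math. Jussieu} 8, 2009.
\bibitem{Gro} B.~H. Gross. On the Langlands correspondence for symplectic motives. \emph{Izv. Math.} 80, 2016.
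\bibitem{HZ} M.~Harris and S.~Zucker. Boundary cohomology of Shimura varieties III. \emph{M\'em. SMF} 85, 2001.
\bibitem{HM} S.~Horinaga and S.~Ma. Holomorphic differential forms on some orthogonal modular varieties. arXiv:2606.31395.
\bibitem{How} R.~Howe. Transcending classical invariant theory. \emph{J. AMS} 2, 1989.
\bibitem{II} A.~Ichino and T.~Ikeda. On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture. \emph{GAFA} 19, 2010.
\bibitem{Jac} H.~Jacquet. A correction to Conducteur des repr\'esentations du groupe lin\'eaire. \emph{Pacific J. Math.} 260, 2012.
\bibitem{JPSS1} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika. Conducteur des repr\'esentations du groupe lin\'eaire. \emph{Math. Ann.} 256, 1981.
\bibitem{JPSS2} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika. Rankin--Selberg convolutions. \emph{Amer. J. Math.} 105, 1983.
\bibitem{JS} H.~Jacquet and J.~Shalika. The Whittaker models of induced representations. \emph{Pacific J. Math.} 109, 1983.
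\bibitem{JiS1} D.~Jiang and D.~Soudry. Generic representations and local Langlands reciprocity law for $p$-adic $\SO_{2n+1}$. In \emph{Contributions to automorphic forms, geometry, and number theory}, 2004.
\bibitem{JiS2} D.~Jiang and D.~Soudry. On the genericity of cuspidal automorphic forms of $\SO(2n+1)$, II. \emph{Compos. Math.} 143, 2007.
\bibitem{Kap} E.~Kaplan. Complementary results on the Rankin--Selberg gamma factors of classical groups. \emph{J. Number Theory} 146, 2015.
\bibitem{Kat} S.~Kato. Irreducibility of principal series representations for Hecke algebras of affine type. \emph{J. Fac. Sci. Univ. Tokyo} 28, 1982.
\bibitem{Kud} S.~Kudla. Algebraic cycles on Shimura varieties of orthogonal type. \emph{Duke Math. J.} 86, 1997.
\bibitem{KM} S.~Kudla and J.~Millson. Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables. \emph{Publ. Math. IH\'ES} 71, 1990.
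\bibitem{Loo} E.~Looijenga. $L^2$-cohomology of locally symmetric varieties. \emph{Compositio Math.} 67, 1988.
\bibitem{MOP} A.~Marian, D.~Oprea and R.~Pandharipande. Segre classes and Hilbert schemes of points. \emph{Ann. Sci. ENS} 50, 2017.
\bibitem{Miy} M.~Miyauchi. Conductors and newforms for non-supercuspidal representations of unramified $\mathrm U(2,1)$. arXiv:1112.4899.
\bibitem{Moe1} C.~M{\oe}glin. Non nullit\'e de certains rel\`evements par s\'eries th\'eta. \emph{J. Lie Theory} 7, 1997.
\bibitem{Moe2} C.~M{\oe}glin. Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques. In \emph{On certain $L$-functions}, Clay Math. Proc. 13, 2011.
\bibitem{MR} C.~M{\oe}glin and D.~Renard. Sur les paquets d'Arthur des groupes classiques r\'eels. \emph{JEMS} 22, 2020.
\bibitem{MW} C.~M{\oe}glin and J.-L. Waldspurger. \emph{Spectral decomposition and Eisenstein series}. Cambridge, 1995.
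\bibitem{PY} R.~Pandharipande and Q.~Yin. Relations in the tautological ring of the moduli space of K3 surfaces. \emph{JEMS} 22, 2020.
\bibitem{Ral} S.~Rallis. On the Howe duality conjecture. \emph{Compositio Math.} 51, 1984.
\bibitem{Ree} M.~Reeder. Old forms on $\GL_n$. \emph{Amer. J. Math.} 113, 1991.
\bibitem{RS} B.~Roberts and R.~Schmidt. \emph{Local newforms for $\mathrm{GSp}(4)$}. Lecture Notes in Math. 1918, 2007.
\bibitem{SS} L.~Saper and M.~Stern. $L_2$-cohomology of arithmetic varieties. \emph{Ann. of Math.} 132, 1990.
\bibitem{Sch} R.~Schmidt. Paramodular forms in CAP representations of $\mathrm{GSp}(4)$. \emph{Acta Arith.} 194, 2020.
\bibitem{Sou1} D.~Soudry. Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$: local theory. \emph{Mem. AMS} 105, 1993.
\bibitem{Sou2} D.~Soudry. Full multiplicativity of gamma factors for $\SO_{2l+1}\times\GL_n$. \emph{Israel J. Math.} 120, 2000.
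\bibitem{Tad} M.~Tadi\'c. On characters of irreducible unitary representations of general linear groups. \emph{Abh. Math. Sem. Univ. Hamburg} 65, 1995.
\bibitem{Tai} O.~Ta\"ibi. Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups. \emph{JEMS} 21, 2019.
\bibitem{Tsa} P.-Y. Tsai. \emph{On newforms for split special odd orthogonal groups}. Thesis, Harvard University, 2013.
\bibitem{VZ} D.~Vogan and G.~Zuckerman. Unitary representations with non-zero cohomology. \emph{Compositio Math.} 53, 1984.
\bibitem{Wal} J.-L. Waldspurger. Articles in \emph{Sur les conjectures de Gross et Prasad I, II}. Ast\'erisque 346--347, 2012.
\end{thebibliography}
\end{document}
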